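\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Gg}{\mathbb{G}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.}\ }

\title{Extremal algebraic relations and finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe, in every characteristic, the algebraic relations that hold on a finite set almost as often as their dimension allows. Suppose an indecomposable variety of dimension $r$ has $|X|^{r-\epsilon}$ points with coordinates in $X$. Then, up to algebraic changes of the separate coordinates, either it is a subgroup of a power of a one-dimensional algebraic group, or it is defined over a finite field of size about $|X|$ that accounts for many of the points. This is Zilber's trichotomy for coarse pseudo-finite dimension. It extends the one-dimensional theorems of Elekes--Szab\'o and Bays--Breuillard to all fields.

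The main step is the case of equality in Hrushovski's Larsen--Pink inequality for graphs: we show that equality always comes from a finite field. We deduce power savings for polynomial expansion, and for incidences with any two-parameter family of curves, over any field with no subfield of the critical size.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple algebraic group, and $\Gamma$ a sufficiently Zariski dense finite subgroup. Larsen and Pink \cite{LP} showed that a subvariety $V$ of bounded degree contains $O(|\Gamma|^{\dim V/\dim G})$ points of $\Gamma$. From subvarieties where this bound is attained they built a finite field, and recognized $\Gamma$ as a group of Lie type over it. The same two steps, an inequality and a study of the case of equality, underlie the description of approximate subgroups of $G$ in \cite{nqf}, \cite{BGT}, \cite{PS}.

In \cite[\S 6]{aer}, as part of a passage from approximate subgroups to approximate equivalence relations, Hrushovski proves a version of the inequality for graphs. Here we take the second step. No group is given now, and the field has to be found from counting alone.

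\smallskip
{\bf The case of equality.}
We work in an ultraproduct of algebraically closed fields. Write $d$ for transcendence degree and $\delta$ for coarse pseudo-finite dimension, so that a set of size $N^{\alpha+o(1)}$ has dimension $\alpha$. An extension of the base is \emph{free} if it does not lower $\delta$ of the tuple in question. See \S\ref{prelim} for details.

Let $a,b$ be tuples with $d(a)=d(b)=n$ and $d(ab)=n+1$, and assume that only constants are algebraic both over $a$ and over $b$. Suppose $\delta(a)=\delta(b)=n$. We think of $(a,b)$ as a typical edge of a bipartite graph with $N^n$ vertices on each side, whose neighbor sets lie on curves. The inequality of \cite{aer} states that $\delta(ab)\leq n+1$. By Lang--Weil, equality is attained by the rational points of varieties over finite fields. We prove the converse.

\begin{thm}\label{equality}
Assume $n\geq 2$ and $\delta(ab)=n+1$. Then over a free extension of the base there is a pseudo-finite subfield $F$ with $\delta(F)=1$, such that each of $a,b$ is interalgebraic with an element of $F^n$.
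\end{thm}

{\bf The trichotomy.}
Let $V\subset\Aa^n$ be an irreducible variety of dimension $r$ and bounded degree. For any finite set $X$ we have $|V\cap X^n|=O(|X|^r)$. The Elekes--Szab\'o problem asks when the exponent $r$ can be approached. We may assume $V$ is \emph{indecomposable}: $n\geq 2$, and $V$ is not a product along any partition of the coordinates.

Let $G$ be $\Gg_a$, $\Gg_m$ or an elliptic curve in Weierstrass form. Let $Z_1,\ldots,Z_n\subset \Aa^1\times G$ be irreducible curves, with both projections nonconstant. We say that $V$ \emph{corresponds} to $W\subset G^n$ via the $Z_i$ if some irreducible subvariety of $\prod Z_i$ projects dominantly to both $V$ and $W$. Points $x\in V$ and $w\in W$ correspond if $(x_i,w_i)\in Z_i$ for each $i$.

\begin{thm}\label{finite}
For all $n,\Delta$ and $\eta>0$ there exist $\epsilon>0$ and $C$ with the following property. Let $k$ be an algebraically closed field, and $V\subset\Aa^n$ an indecomposable irreducible variety over $k$, of dimension $r$ and degree at most $\Delta$. Let $X\subset k$ be finite, with $|X|=N\geq C$ and
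\[ |V\cap X^n|\geq N^{r-\epsilon}.\]
Then $V$ corresponds, via curves of degree at most $C$, to a variety $W\subset G^n$ satisfying one of the following.
\begin{enumerate}
\item $W$ is a connected algebraic subgroup of $G^n$.
\item $G=\Gg_a$, and $W$ is defined over a finite field $\Ff_q$ with $N^{1-\eta}\leq q\leq N^{1+\eta}$. At least $N^{r-\eta}$ points of $V\cap X^n$ correspond to points of $W(\Ff_q)$. Moreover $\Ff_q$ is contained in the field generated by $X$.
\end{enumerate}
\end{thm}

The trivial case of the trichotomy appears within (1), as the diagonal subgroup. The constants do not depend on the characteristic. They are obtained by compactness, and we give no values for them.

\smallskip
{\bf Incidences and expansion.}
A graph as in the next statement always has $O(m^{3/2})$ edges \cite{MST}. We find the only obstruction to a better exponent.

\begin{cor}\label{incidences}
For all $\Delta,s$ and $\eta>0$ there exist $\epsilon>0$ and $C$ with the following property. Let $k_0$ be a field, $\rho\in k_0[X,Y,U,V]$ of degree at most $\Delta$, and $A,B\subset k_0^2$ of size at most $m$, where $m\geq C$. Suppose the graph $\{(a,b)\in A\times B:\rho(a,b)=0\}$ contains no $K_{s,s}$ and has at least $m^{3/2-\epsilon}$ edges. Then $k_0$ has a subfield of size between $m^{1/2-\eta}$ and $m^{1/2+\eta}$.
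\end{cor}

\begin{cor}\label{expansion}
For all $\Delta$ and $\eta>0$ there exist $\epsilon>0$ and $C$ with the following property. Let $k_0$ be a field, and let $f\in k_0[X,Y]$ have degree at most $\Delta$ and involve both variables. Assume the graph of $f$ does not correspond to a subgroup of any $G^3$. Let $A\subset k_0$ be finite, with $|A|\geq C$. If $k_0$ has no subfield of size between $|A|^{1-\eta}$ and $|A|^{1+\eta}$, then $|f(A,A)|\geq |A|^{1+\epsilon}$.
\end{cor}

For instance this applies in the whole range $C\leq |A|\leq |k_0|^{1-\eta}$ when $k_0=\Ff_p$, or when $k_0=\Ff_{2^\ell}$ with $\ell$ prime.

\smallskip
{\bf The proof.}
Everything reduces to Theorem \ref{equality} for $n=2$, where $a$ is a point of a plane and $b$ a curve through it. In \S\ref{frobenius} we find by interpolation a surface in the incidence variety that contains the fibers over both $a$ and $b$. B\'ezout's theorem forces this surface to be inseparable over the plane of curves, to a degree $q=N^{1+o(1)}$. Its tangent cone along a fiber then gives an equation $g(x,x^q)=0$ of degree $N^{o(1)}$, satisfied by our points on the curve $b$. In \S\ref{field} we show that such equations must respect the formal branches of the curves. Hence a certain Taylor coefficient lies on an affine line over a finite field. The trichotomy and the finite statements are deduced in \S\ref{trichotomy} and \S\ref{passage}.

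\smallskip
{\bf Related work.}
In characteristic zero only (1) occurs in Theorem \ref{finite}. This is due to Elekes and Szab\'o \cite{ES} for $n=3$, following \cite{ER}, and to Bays and Breuillard \cite{BB} in general. Their proofs rest on Szemer\'edi--Trotter bounds. They also treat coordinates of higher dimension, which we do not. The reading of these bounds as modularity is from \cite[\S 5]{psf}, as is the proposal that in positive characteristic subfields should be the only source of non-modularity. The passage from modularity to groups in \S\ref{trichotomy} follows these sources.

In positive characteristic, there are incidence bounds for lines \cite{BKT}, \cite{SdZ} and for M\"obius hyperbolas \cite{bourgain}. Expansion is proved in \cite{BT} for certain classes of polynomials, and in \cite{BT}, \cite{tao} for large sets. Bays and Martin \cite{BM} obtain an Elekes--Szab\'o theorem over a fixed finitely generated field.

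The interpolation in \S\ref{frobenius} descends from Stepanov's method and from \cite{GS}. The device of treating the unknown slope of the curve as an additional variable is not mine. I recall it from recent work on list decoding \cite{BCPZZ}, and from Lewko's proof \cite{lewko} of the Szemer\'edi--Trotter bound for lines, with an error term depending on the characteristic. These two references are given from memory, and no result of theirs is used. When $|X|\leq p^{1-\eta}$, Claims 1--3 of \S\ref{frobenius} already exclude the extremal configurations. They adapt that device to curves, and I claim no priority in that range. What is new, as far as I know, is the recognition of the field, and with it the results in arbitrary characteristic.

The argument of \S\ref{field} is in the spirit of the jet space proof \cite{PZ} of the dichotomy for difference fields (cf.\ \cite{CHP}), though our difference equations have unbounded degree. The use of a higher Taylor coefficient in place of a slope is familiar from work on the restricted trichotomy, e.g.\ \cite{HS}.

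\section{Preliminaries}\label{prelim}

\subsection{Coarse dimension}
Let $k_j$ be algebraically closed fields, and let $N_j\to\infty$. For each $j$, form the structure whose sorts are $k_j$, $\mathbb{R}$, and their iterated products and power sets. Give it the natural operations and relations, a constant for $N_j$, and a well-ordering of each sort. We work in a nonprincipal ultraproduct of these structures. It is $\aleph_1$-saturated, in a countable language with definable Skolem functions.

Let $K$ be its field and $N$ its constant. Let $p$ be the internal characteristic, either $0$ or a possibly nonstandard prime. Internal finite sets, polynomials, varieties and power series are elements of the structure, and the usual theorems apply to them by \L o\'s's theorem. A \emph{pseudo-finite subfield} is an internally finite subfield of $K$.

A \emph{base} is a countable definably closed set $M$. It is thus an elementary submodel. We write $M\langle c\rangle$ for the base generated by $M$ and $c$. For a nonempty definable set $X$, let $\delta(X)\in[0,\infty]$ be the standard part of $\log_N|X|$. Let $\delta(a/M)$ be the infimum of $\delta(X)$ over the $M$-definable sets $X\ni a$. We use the following basic facts (\cite[\S 2]{psf}, \cite[\S 2]{BB}).
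\begin{itemize}
\item[(D1)] $\delta(ab/M)=\delta(a/Mb)+\delta(b/M)$.
\item[(D2)] A nonempty $M$-definable set $X$ has an element $a$ with $\delta(a/M)=\delta(X)$. If $M\subset M'$, any $\tp(a/M)$ has a realization $a'$ with $\delta(a'/M')=\delta(a/M)$.
\end{itemize}

We call $M'\supset M$ \emph{free} for $a$ if $\delta(a/M')=\delta(a/M)$. If $M'$ is free for a subtuple $x$ of $a$, then by (D2) and saturation some conjugate of $M'$ over $Mx$ is free for $a$.

An internal natural number is \emph{small} if it is at most $N^\eta$ for every standard $\eta>0$. A small number has $\delta=0$, so adding it to the base is always free. In particular, given a definable list of small length, we may add the index of any one entry to the base.

\subsection{Algebraic notions}
For a finite tuple $c$ from $K$, we let $\acl(Mc)$ be the algebraic closure of the field $(M\cap K)(c)$ in the ordinary sense, and $d(a/Mc)$ the transcendence degree over it. The words \emph{algebraic}, \emph{interalgebraic}, \emph{independent} and \emph{locus} always refer to ordinary polynomials, of standard degree. We have $\acl(Mc)\subset M\langle c\rangle$, but the latter also contains elements such as $c^q$, for nonstandard $q\in M$. When the base is fixed we omit it from the notation.

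Every variety has a least field of definition. If $E\subset E'$ are algebraically closed, the locus of $a$ over $E'$ is defined over $E$ iff $d(a/E')=d(a/E)$. The condition $\acl(a)\cap\acl(b)=M\cap K$ depends only on the locus of $(a,b)$, since a counterexample over a larger field specializes to one over $M\cap K$.

\subsection{Coherent tuples}\label{coherent}
Let $\bar x$ be a tuple from $K$ with $\delta(x_i)\leq 1$ for each $i$. Choosing a transcendence basis, we see that $\delta(\bar x/c)\leq d(\bar x/c)$ for any $c$, and likewise over any larger base. We call $\bar x$ \emph{coherent} if in addition $\delta(\bar x)=d(\bar x)$.

In this case additivity gives $\delta(\bar y/\bar z)=d(\bar y/\bar z)$ for all subtuples $\bar y,\bar z$. Hence $\bar x$ remains coherent over $M\langle\bar z\rangle$, with the same locus as over $\acl(M\bar z)$. It also remains coherent, with the same locus, over any free extension.

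\subsection{Pairs and paths}
Let $n\geq 2$. We call $(a,b)$ an \emph{$n$-pair} if
\[ d(a)=d(b)=n,\qquad d(ab)=n+1,\qquad \acl(a)\cap\acl(b)=M\cap K.\]
It is \emph{extremal} if also $\delta(a)=\delta(b)=n$ and $\delta(ab)=n+1$. Either tuple may be replaced by an interalgebraic one.

A \emph{path} is a sequence $e_0,e_1,\ldots$ whose consecutive pairs realize alternately $\tp(a,b)$ and $\tp(b,a)$, starting with either, such that no term is algebraic over its predecessors. The next argument is from \cite[\S 6]{aer}.

\begin{lem}\label{paths}
For an $n$-pair, any path $e_0,\ldots,e_n$ is algebraic over its two ends.
\end{lem}

\begin{proof}
Since $d(e_{i+1}/e_i)=1$, the term $e_{i+1}$ is independent from $e_0$ over $e_i$. So
\[d(e_0/e_{i+1})\geq d(e_0/e_ie_{i+1})=d(e_0/e_i).\]
If equality holds, the locus of $e_0$ over $\acl(e_ie_{i+1})$ is defined over $\acl(e_i)\cap\acl(e_{i+1})$, hence over $M$, and $d(e_0/e_i)=n$. Thus $d(e_0/e_i)$ increases strictly until it reaches $n$. It follows that $d(e_0e_n)=2n=d(e_0\cdots e_n)$.
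\end{proof}

In particular, for a $2$-pair with $\delta(a/b)>0$ we have
\begin{equation}\label{lp}
\delta(b)+2\delta(a/b)\leq 2\delta(a).
\end{equation}
Indeed let $a'$ realize $\tp(a/Mb)$, with $\delta(a'/ab)=\delta(a/b)$. Then $a,b,a'$ is a path, so the left side equals $\delta(aa')$.

Now let $(a,b)$ be extremal. To \emph{attach a path} at $a$ is to choose a path $a=e_0,\ldots,e_n$ in which each new term has $\delta=1$ over $a,b$ and everything else chosen so far. This is possible by (D2), and likewise at $b$. By Lemma \ref{paths} we have $\delta(e_n/ab)=n=\delta(e_n)$. So $M\langle e_n\rangle$ is free for $(a,b)$.

\begin{lem}\label{persist}
An extremal pair remains extremal, with the same locus, over any free extension $M'$.
\end{lem}

\begin{proof}
The values of $\delta$ persist by (D1). Attach a path at $a$, with each step of dimension $1$ over $M'$ as well. Then $\delta(e_0\cdots e_{n-1}/M'e_n)\geq 2n-n=n$. Since $\delta(e_i/e_{i+1})=1$, no $e_i$ with $i<n$ is algebraic over $M'e_{i+1}\cdots e_n$. By Lemma \ref{paths}, $d(a/M'e_n)\geq n$. Also $b\notin\acl(M'a)$, so $d(ab/M')=n+1$.
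\end{proof}

\begin{lem}\label{coordinates}
Let $(a,b)$ be an extremal $2$-pair, and let $x\in K$ be interalgebraic with $a$ over $M\langle b\rangle$. Then there are a free extension $M'$ and realizations $(x_1,b_1)$, $(x_2,b_2)$ of $\tp(x,b/M)$, with $b_i\in M'$, such that $b$ is interalgebraic with $(x_1,x_2)$ over $M'$. We have $\delta(x_i/M')=1$.
\end{lem}

\begin{proof}
Attach two paths $b,a_i,b_i$ at $b$, and let $M'=M\langle b_1,b_2\rangle$. By Lemma \ref{paths}, $a_i\in\acl(M'b)$. As $a_1,b,a_2$ is also a path, $b\in\acl(Ma_1a_2)$. Choose $x_i$ so that $(a_i,b_i,x_i)$ realizes $\tp(a,b,x/M)$. Then $\delta(x_i/M')\leq 1$, while $\delta(x_1x_2/M')=2$.
\end{proof}

\subsection{The moving coefficient}\label{moving}
Let $(a,b)$ be a $2$-pair. Let $C_a$ be the locus of $b$ over $\acl(a)$, and $C_b$ the locus of $a$ over $\acl(b)$. These are irreducible curves.

Let $c$ generate the field of definition of $C_a$. Then $d(c/b)=d(c)-1$. If $d(c)=1$, this contradicts $\acl(a)\cap\acl(b)=M\cap K$. So $d(c)=2$, and \emph{$a$ is algebraic over the field of definition of $C_a$}. The same holds for $b$ and $C_b$.

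Suppose $b=(u,v)\in K^2$, and the equation of $C_a$ has nonzero derivative in the second variable. Then $C_a$ is given near $b$ by
\[ (u+t,\ v+h(t)),\qquad h(t)=\sum_{i\geq 1}c_it^i, \]
where $c_i\in\acl(ab)$ for standard $i$. If all these $c_i$ lay in $\acl(b)$, then $C_a$ would be defined over $\acl(b)$, which is not the case. So there is a least standard $\nu$ with $c_\nu\notin\acl(b)$. We call $c_\nu$ the \emph{moving coefficient}. It is interalgebraic with $a$ over $Mb$.

\section{A Frobenius equation}\label{frobenius}

\begin{prop}\label{frob}
Let $(a,b)$ be an extremal $2$-pair. Then $p>0$, and after a free extension of the base there exist:
\begin{itemize}
\item a power $q\in M$ of $p$, with $q=N^{1+o(1)}$;
\item an element $x\in K$, interalgebraic with $a$ over $Mb$;
\item an irreducible polynomial $g\in M\langle b\rangle$ of small degree, with $g(x,x^q)=0$.
\end{itemize}
\end{prop}

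\emph{Preliminaries to the proof.}
We may take $a=(x,y)$ and $b=(u,v)$ in $K^2$. The locus $R$ of $(a,b)$ is given by an irreducible polynomial $\rho(X,Y,U,V)$. If $\rho_X=\rho_Y=0$, replace $a$ by $a^p$, and treat $b$ in the same way. This lowers the degree, so after finitely many steps, and a reordering of coordinates, $\rho_Y\neq 0$ and $\rho_V\neq 0$. Then $(a,b)$ lies in
\[R^\circ=\{\rho=0,\ \rho_Y\rho_V\neq 0\},\]
and $x$ is interalgebraic with $a$ over $Mb$. The two projections $R^\circ\to\Aa^3$ that omit $V$ or $Y$ are \'etale. Let $e=\deg\rho$. Implied constants depend only on $e$.

The \emph{bidegree} of a polynomial is the pair of its degrees in $(X,Y)$ and in $(U,V)$. Let $Y(t)=Y+\cdots$ be the power series, with coefficients regular on $R^\circ$, that solves $\rho(X+t,Y(t),U,V)=0$. For $\Phi\in K[X,Y,U]$ of bidegree at most $(D,s)$, we can write
\begin{equation}\label{taylor}
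\Phi(X+t,Y(t),U)=\sum_{j\geq 0}\rho_Y^{-2j}\,\Phi_j\,t^j ,
\end{equation}
where $\Phi_j\in K[X,Y,U,V]$ is linear in $\Phi$, and has bidegree at most $(D+2ej,\,s+2ej)$.

To see this, let $\rho_{il}$ be the coefficient of $t^iz^l$ in $\rho(X+t,Y+z,U,V)$. Put $t=\rho_Y^2\tau$ and $z=\rho_Yw$. The equation for $z=Y(t)-Y$ becomes
\[ w=-\sum_{2i+l\geq 2}\rho_{il}\,\rho_Y^{2i+l-2}\,\tau^iw^l .\]
By induction, the coefficient of $\tau^j$ in $w$ is a polynomial of degree at most $(2j-1)e$. So the coefficients of $\tau^j$ in $t$ and in $z$ have degree at most $2ej$. Substituting in $\Phi$ gives \eqref{taylor}.

\begin{proof}[Proof of Proposition \ref{frob}]
We pass to free extensions of the base as needed, using Lemma \ref{persist}.

\claim{1} There is an irreducible $\Phi\in K[X,Y,U]$, lying in $M$ and involving $U$, such that $\Phi(X,Y,u)$ vanishes on $C_b$. It has bidegree at most $(D,s)$, where $s$ is small and $D=N^{1+o(1)}$.

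\smallskip
By saturation there is an internally finite set $I$ of realizations of $\tp(a,b/M)$ with $\delta(I)=3$. By (D2), after conjugating $I$, we may assume $(a,b)\in I$ and that $M\langle I\rangle$ is free. Add $I$ to the base, and let $A$ be its first projection. Then $\delta(A)=2$, and $\rho(a',U,V)$ is a nonzero polynomial for every $a'\in A$.

The set $A_b=\{a'\in A\cap C_b:\rho_Y(a',b)\neq0\}$ is definable over $M\langle b\rangle$ and contains $a$. So there is a small $L$ with
\[|A|\leq LN^2,\qquad |A_b|\geq N/L.\]
Add $L$ to the base. Let $s=\kappa L^3$, where $\kappa$ is a large standard integer.

We ask that $\rho(a',U,V)$ divide $\Phi_j(a',U,V)$, for all $a'\in A$ and all $j<s$. Modulo a nonzero polynomial of degree at most $e$, the polynomials in $U,V$ of degree $O(s)$ span a space of dimension $O(s)$. So we have imposed $O(|A|s^2)$ linear conditions on $\Phi$. There are at least $D^2s/2$ unknown coefficients. Hence there is a nonzero solution for some $D$ with $N\leq D=O(N\sqrt{Ls})$, and we can take it in $M$.

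At each point of $A_b$ the curve $C_b$ is smooth, and by \eqref{taylor} the function $\Phi(X,Y,u)$ vanishes on it to order at least $s$. If this function is not identically zero on $C_b$, B\'ezout's theorem gives $sN/L\leq eD$, and so $s=O(L^3)$. This is false for large $\kappa$.

Thus some irreducible factor of $\Phi$ vanishes on $C_b\times\{u\}$. If it did not involve $U$, then $C_b$ would belong to an $M$-definable set of at most $D$ curves, and \S\ref{moving} would give $\delta(b)\leq 1$. So it is one of the at most $s$ factors that involve $U$. Add it to the base, and rename it $\Phi$. This proves Claim 1.

\medskip
Since $\rho$ involves $V$ and $\Phi$ does not, the set $\{\rho=\Phi=0\}$ has pure dimension $2$. Let $S$ be a component containing $C_b\times\{b\}$. A component that meets $R^\circ$ dominates the surface $\Phi=0$ in $\Aa^3$. So there are at most $e$ such components, and $S\in M$. We have $\deg S=O(D)$.

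\claim{2} $S$ contains $\{a\}\times C_a$.

\smallskip
The projection of $S$ to the $(X,Y)$-plane is dominant, of degree at most $es$. By Zariski's main theorem, its quasi-finite locus is an open subset of a finite cover of the plane, of the same degree. As the plane is normal, each fiber has at most $es$ isolated points. Since $\delta(b/a)=1$, the point $b$ is not isolated in the fiber over $a$. So this fiber contains a component of the curve $\rho(a,U,V)=0$ through $b$. The only such component is $C_a$. This proves Claim 2.

\medskip
Let $G(X,U,V)$ be the irreducible equation of the image of $S$ under the projection omitting $Y$. We take $G\in M$; it has degree $O(D)$. By Claim 2, $G(x,U,V)$ vanishes on $C_a$. As $C_a$ is not defined over $M$, the polynomial $G$ must involve $X$. Write
\[ G=H(X^q,U,V),\]
with $q$ the largest possible power of $p$. (Take $q=1$ if $p=0$.) Then the derivative $H_X$ of $H$ in its first variable is nonzero.

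\claim{3} $q=N^{1+o(1)}$. In particular $p>0$, and $H$ has small degree in $X$.

\smallskip
Both projections are \'etale on $R^\circ$, so both $\Phi$ and $G$ are uniformizers of the local ring $\mathcal{O}_{R,S}$. The substitution $X\mapsto X+t$, $Y\mapsto Y(t)$, followed by restriction to $S$, is a ring homomorphism $\mathcal{O}_{R,S}\to K(S)[[t]]$. So the images of $\Phi$ and $G$ have the same order in $t$. The image of $G$ is
\[H_X(X^q,U,V)\,t^q+\cdots.\]
The leading coefficient does not vanish on $S$, since it is a nonzero polynomial of lower degree in $X$ than $G$. Therefore $\Phi_q$ does not vanish identically on $S$.

On the other hand, by Claim 1 every $\Phi_j$ vanishes on $C_b\times\{b\}$. Consider the components of $S\cap\{\Phi_q=0\}$ of the form $C'\times\{b'\}$, with $X$ nonconstant on the curve $C'$. Let $B$ be the set of $b'$ that occur. Then $B$ is definable over $M$, and $b\in B$.

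To bound $|B|$, cut with a general hyperplane $X=x_0$. This meets each of these components, and meets $S\cap\{\Phi_q=0\}$ in a finite set. The section of $S$ is a union of components of the curve $\rho=\Phi=0$ in the hyperplane. Apply B\'ezout's theorem in $\Pp^1\times\Pp^2$, with coordinates $Y$ and $(U,V)$, to the bidegrees $(e,e)$, $(D,s)$ and $(D+2eq,s+2eq)$. We obtain
\[ |B|\leq es(s+2eq)+eD(s+2eq)+es(D+2eq)=O(Dsq).\]
Since $\delta(B)\geq 2$, we have $q\geq N^{1-o(1)}$. Also $q\deg_XH\leq\deg G=O(D)$. This proves Claim 3.

\medskip
Write $H=\sum_i H_i(U,V)X^i$. For $b'\in K^2$, let $\mu(b')$ be the least order of vanishing at $b'$ of any $H_i$.

\claim{4} $\mu(b)$ is small.

\smallskip
As $G$ is irreducible and involves $X$, the $H_i$ have no common factor. So one of them does not vanish on $C_a$, and by B\'ezout's theorem $\sum_{b'\in C_a}\mu(b')=O(D)$. For standard $\eta>0$, the set $\{b'\in C_a:\mu(b')\geq N^\eta\}$ thus has at most $N^{1-\eta+o(1)}$ elements. It is definable over $M\langle a\rangle$, so it does not contain $b$. This proves Claim 4.

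\medskip
Now let $c_\nu$ be the moving coefficient of $C_a$ at $b$. Introduce coordinates $t,w$ on the $(U,V)$-plane by
\[U=u+t,\qquad V=v+c_1t+\cdots+c_{\nu-1}t^{\nu-1}+w,\]
and write $H=\sum h_{ij}(X)t^iw^j$. The least value of $i+j$ with $h_{ij}\neq0$ is $\mu(b)$. Let $\omega$ be the least such value of $i+\nu j$, so that $\omega\leq\nu\mu(b)$. Put
\[ g_0(X,T)=\sum_{i+\nu j=\omega}h_{ij}(X)T^j .\]
This is a nonzero polynomial in $M\langle b\rangle$. By Claims 3 and 4 it has small degree.

The branch of $C_a$ at $b$ is $w=c_\nu t^\nu+\cdots$, and $H(x^q,U,V)$ vanishes on it. Taking the coefficient of $t^\omega$ gives
\[g_0(x^q,c_\nu)=0.\]
Finally, $x$ and $c_\nu$ are interalgebraic over $Mb$, and are not in $\acl(b)$. So $\phi(x,c_\nu)=0$ for an irreducible $\phi(X',T)$ over $\acl(b)$, of standard degree and involving both variables. It cannot divide $g_0(X,T)$. Their resultant in $T$ is therefore a nonzero polynomial in $X',X$ of small degree, vanishing at $(x,x^q)$. Let $g$ be an irreducible factor vanishing there, and add its index to the base.
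\end{proof}

\section{From Frobenius equations to a field}\label{field}

If $f$ is a polynomial or a power series and $Q\in p^{\mathbb{Z}}$, we write $f^{[Q]}$ for the result of raising its coefficients to the power $Q$. The exponent of $p$ may be nonstandard.

\begin{thm}\label{plane}
Let $(a,b)$ be an extremal $2$-pair. Over a free extension of the base there is a pseudo-finite subfield $F$ with $\delta(F)=1$, such that each of $a,b$ is interalgebraic with an element of $F^2$.
\end{thm}

\begin{proof}
By Proposition \ref{frob} and Lemma \ref{coordinates}, we may assume that $b=(x_1,x_2)$ with $\delta(x_i)=1$, and
\[ g_i(x_i,y_i)=0,\qquad y_i=x_i^q .\]
Here $q=N^{1+o(1)}$, the $g_i$ are irreducible of small degree, and $q,g_1,g_2\in M$.

\claim{1} There are integers $m_i\in M$ with $p^{|m_i|}$ small, and power series $\psi_i(w)=\gamma_iw+\cdots$ in $M\langle b\rangle$ with $\gamma_i\neq0$, such that for $t,z\in\tau K[[\tau]]$,
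\[ g_i(x_i+t,y_i+z)=0\quad\text{implies}\quad z=\psi_i(t^{p^{m_i}}).\]
If $m_i<0$, this is read in the perfect closure of $K[[\tau]]$.

\smallskip
Since $\delta(x_i)=\delta(y_i)=1$, the polynomial $g_i$ involves both variables. Write $g_i(X,Y)=\tilde g(X^{p^\alpha},Y^{p^\beta})$, with $\alpha,\beta$ maximal. Then $\tilde g$ is irreducible, and both its partial derivatives are nonzero. By B\'ezout's theorem they vanish at only a small number of points of the curve $\tilde g=0$. So neither vanishes at $(x_i^{p^\alpha},y_i^{p^\beta})$. The implicit function theorem gives $z^{p^\beta}=\chi(t^{p^\alpha})$, for a power series $\chi$ of order one. Take $m_i=\alpha-\beta$ and $\psi_i=\chi^{[p^{-\beta}]}$. This proves Claim 1.

\medskip
Let $f$ be the equation of $C_a$. Exchanging $x_1$ and $x_2$ if necessary, we may assume $f$ has nonzero derivative in the second variable. Let $h(t)=\sum c_it^i$ and $c_\nu$ be as in \S\ref{moving}. In particular $h\neq0$.

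\claim{2} We have $m_1=m_2=:m$, and
\begin{equation}\label{conjugacy}
\psi_2\circ h^{[p^m]}=h^{[q]}\circ\psi_1 .
\end{equation}

\smallskip
Let $Z\subset\Aa^4$ be given by
\[ f(X_1,X_2)=f^{[q]}(Y_1,Y_2)=g_1(X_1,Y_1)=g_2(X_2,Y_2)=0 .\]
It is definable over $M\langle a\rangle$, and contains $(x_1,x_2,y_1,y_2)$. By B\'ezout's theorem it has a small number of isolated points. Since $\delta(b/a)=1$, our point is not among them. So $Z$ contains a nonconstant formal arc $(x_1+t_1,x_2+t_2,y_1+z_1,y_2+z_2)$, with $t_i,z_i\in\tau K[[\tau]]$. The four equations give
\[ t_2=h(t_1),\qquad z_2=h^{[q]}(z_1),\qquad z_i=\psi_i(t_i^{p^{m_i}}).\]
Hence $t_1\neq0$, and
\[ \psi_2\bigl(h(t_1)^{p^{m_2}}\bigr)=h^{[q]}\bigl(\psi_1(t_1^{p^{m_1}})\bigr).\]
Comparing orders in $\tau$ gives $m_1=m_2$. The two sides of \eqref{conjugacy} now agree at $t_1^{p^m}$. This element is nonzero and of positive order, so they are equal. This proves Claim 2.

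\medskip
Let $F\in M$ be the subfield with $q/p^m$ elements. As $p^{|m|}$ is small, $\delta(F)=1$.

Compare the coefficients of $w^\nu$ in \eqref{conjugacy}. The coefficients of the $\psi_i$ lie in $M\langle b\rangle$, and so do $c_1,\ldots,c_{\nu-1}$. We obtain
\[ \gamma_1^\nu\, c_\nu^{\,q}-\gamma_2\,c_\nu^{\,p^m}=\theta,\qquad \theta\in M\langle b\rangle .\]
View this as an equation for $c_\nu$. Two nonzero solutions of the homogeneous equation have their ratio in $F$, and the solution set is an affine line over $F$. This line is definable over the model $M\langle b\rangle$, so it has two distinct points $c',c''$ there. Thus
\[\lambda=(c_\nu-c')/(c''-c')\]
lies in $F$, and is interalgebraic with $a$ over $M\langle b\rangle$.

Apply Lemma \ref{coordinates} to $\lambda$. Over a free extension, $b$ becomes interalgebraic with an element of $F^2$. One of its two coordinates is interalgebraic with $b$ over $a$. So Lemma \ref{coordinates} applies again with the roles of $a,b$ exchanged, and gives the statement for $a$.
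\end{proof}

\section{The trichotomy}\label{trichotomy}

\begin{defn}
An element $x\in K$ with $\delta(x/M)=1$ is \emph{field-like} over $M$ if there are an extension $M'$, free for $x$, and a pseudo-finite subfield $F\in M'$ with $\delta(F)=1$, such that $x$ is interalgebraic over $M'$ with an element of $F$.
\end{defn}

This depends only on $\tp(x/M)$, and is preserved by interalgebraicity. If $\delta(x/M)\leq1$ and $x$ is field-like over a larger base, then it is field-like over $M$.

\begin{prop}[modularity]\label{modular}
Let $\bar a\bar b$ be coherent, and assume no coordinate of $\bar a$ is field-like. Then the locus $W$ of $\bar a$ over $\acl(\bar b)$ is defined over $\acl(\bar a)$. Equivalently, $\bar a$ and $\bar b$ are independent over $\acl(\bar a)\cap\acl(\bar b)$.
\end{prop}

\begin{proof}
Let $r=\dim W$. The case $r=0$ is trivial.

\emph{Plane curves.} Suppose $\bar a=(x,y)$ and $r=1$. Let $c$ generate the field of definition of $W$. If $d(c)=0$ we are done. If $d(c)=1$, then $\bar a$ and $c$ are dependent, so $c\in\acl(\bar a)$.

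Suppose $d(c)\geq2$. Add coordinates of $\bar b$ to the base one at a time. By \S\ref{coherent} each step lowers $d(c)$ by at most one, so we can arrange that $d(c)=2$. As $W$ is not defined over the base, $d(\bar a)=2$. If a nonconstant $z$ lay in $\acl(\bar a)\cap\acl(c)$, then $d(\bar a/z)=1$ and $W$ would be defined over $\acl(z)$. So $(\bar a,c)$ is a $2$-pair.

By coherence, $\delta(\bar a)=2$ and $1=\delta(\bar a/\bar b)\leq\delta(\bar a/c)\leq d(\bar a/c)=1$. Also
\[\delta(c)=\delta(\bar b)-\delta(\bar b/c)\geq d(\bar b)-d(\bar b/c)=2,\]
while $\delta(c)\leq2$ by \eqref{lp}. So the pair is extremal. By Theorem \ref{plane}, $(x,y)$ is interalgebraic with an element of $F^2$ over a free extension $M'$. Over $M'\langle x\rangle$, the element $y$ is interalgebraic with one of its coordinates. So $y$ is field-like, a contradiction.

\emph{Curves.} Suppose $r=1$, and $a_1\notin\acl(\bar b)$. The locus of each $(a_1,a_j)$ over $\acl(\bar b)$ is a plane curve, hence defined over $\acl(\bar a)$. And $W$ is a component of the intersection of the cylinders over these curves.

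\emph{The general case.} Let $a_1,\ldots,a_r$ be independent over $\bar b$. For $i\leq r$, let $W_i(\bar a)$ be the locus of $\bar a$ over the algebraic closure of $\bar b$ and the $a_j$ with $j\leq r$, $j\neq i$. This is a curve. Apply the previous case with these $a_j$ added to the base. By \S\ref{coherent} this creates no other algebraic relations, so $W_i(\bar a)$ is defined over $\acl(\bar a)$. By conjugation in the pure field, the same holds for any generic point of $W$ over $\acl(\bar b)$.

Put $\bar a^0=\bar a$, and let $\bar a^i$ be a generic point of $W_i(\bar a^{i-1})$ over everything chosen so far. Each $\bar a^i$ is a generic point of $W$ over $\acl(\bar b)$, and $d(\bar a^i/\bar a^{i-1})\leq1$. So $d(\bar a^r/\bar a)\leq r$. The $i$-th coordinate was renewed at step $i$ and not changed afterwards, so $d(\bar a^r/\bar a\bar b)=r$. Thus $W$ is the locus of $\bar a^r$ over $\acl(\bar a\bar b)$, and is defined over $\acl(\bar a)$.
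\end{proof}

Call a tuple indecomposable if its locus is. Equivalently, it has at least two coordinates, and the matroid of algebraic dependence on them is connected. So any two coordinates lie in a common circuit, i.e.\ a minimal dependent set.

\begin{lem}\label{spread}
Let $\bar x$ be coherent and indecomposable. Over some free extension of $M$, each $x_j$ is interalgebraic with a realization of $\tp(x_1/M)$.
\end{lem}

\begin{proof}
For each $j\neq1$ in turn, take a circuit $(x_1,x_j,\bar c)$. Then $\delta(\bar c/x_j)=\delta(\bar c)$. Choose $(x_1',\bar c')$ realizing $\tp(x_1,\bar c/Mx_j)$, such that $\bar c'$ has dimension $\delta(\bar c)$ over $\bar x$ and all previous choices. By (D1), adding all the $\bar c'$ to the base is free for $\bar x$. It makes $x_j$ interalgebraic with $x_1'$.
\end{proof}

\subsection{The group configuration}\label{config}
We use the following case of Hrushovski's theorem; see \cite[Ch.~5]{pillay} and \cite{EH}. Let $E$ be an algebraically closed field. Suppose six field elements, pairwise independent over $E$, are placed at the vertices of a complete quadrilateral, so that three are dependent iff they are collinear. Then the elements on a given line are interalgebraic over $E$ with $g,h,g+h$ respectively, where $g,h$ are points of a connected one-dimensional algebraic group $G$ over $E$.

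The theorem is often stated over an independent extension of $E$. The group and the correspondences specialize to $E$, since $E$ is algebraically closed. The group $G$ is $\Gg_a$, $\Gg_m$ or an elliptic curve. Each of its points is interalgebraic with a single field element, and we use the terminology above accordingly.

\begin{thm}[trichotomy]\label{tri}
Let $\bar x=(x_1,\ldots,x_n)$ be coherent and indecomposable. Over a free extension of the base, the following holds.
\begin{enumerate}
\item If no $x_i$ is field-like, there are a connected one-dimensional algebraic group $G$ and points $g_i\in G$, interalgebraic with $x_i$, such that the locus of $\bar g$ is a subgroup of $G^n$.
\item If some $x_i$ is field-like, there are a pseudo-finite subfield $F$ with $\delta(F)=1$ and elements $\lambda_i\in F$, interalgebraic with $x_i$. The locus of $\bar\lambda$ is defined over $F$.
\end{enumerate}
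\end{thm}

\begin{proof}
(2) Say $x_1$ is field-like. Conjugate the witnessing base over $Mx_1$ so that it is free for $\bar x$, and apply Lemma \ref{spread} over it. This gives the $\lambda_i$. Let $W$ be the locus of $\bar\lambda$, and $q=|F|$. The conjugate of $W$ under the $q$-th power map is also defined over the base, and contains $\bar\lambda$. So it equals $W$, and $W$ is defined over $F$.

(1) If $d(\bar x)=1$, take the diagonal of $\Gg_a^n$. Otherwise there is a circuit with at least three elements, say $(x_1,x_2,x_3,\bar c)$. Choose $(y,z,\bar c')$ realizing $\tp(x_2,x_3,\bar c/Mx_1)$, with $\delta(\bar c'/\bar x)=\delta(\bar c)$. Add $\bar c'$ to the base; this is free for $\bar x$. Now $(x_1,y,z)$ is a coherent circuit, and none of its elements is field-like.

Choose $(y',z')$ realizing $\tp(y,z/Mx_1)$, with $\delta(y'z'/x_1yz)=1$. The five elements form a coherent tuple of transcendence degree $3$. We have $d(yy')=d(zz')=2$ and $d(yy'/zz')=1$. By Proposition \ref{modular} there is a nonconstant
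\[w\in\acl(yy')\cap\acl(zz').\]
Each of $y,y'$ is independent from $zz'$, and each of $z,z'$ from $yy'$. So all four are independent from $w$, and the triples
\[x_1yz,\qquad x_1y'z',\qquad yy'w,\qquad zz'w\]
are circuits. They are the lines of a complete quadrilateral. Any non-collinear triple contains two points of some line, and so has all six points in its algebraic closure. It is therefore independent. By \S\ref{config} we obtain $G$, and points $g,h,g+h$ interalgebraic with $x_1,y,z$.

Call the present base $M_0$. By Lemma \ref{spread} we pass to a free extension over which each $x_i$ is interalgebraic with a realization $g_i$ of $\tp(g/M_0)$. Choose $h_1,\ldots,h_n$ in turn, so that $(g_i,h_i)$ realizes $\tp(g,h/M_0)$ and $h_i$ has $\delta=1$ over everything chosen so far. Then $\delta(g_i+h_i)\leq1$, and $g_i+h_i$ is not field-like. The tuple $(\bar g+\bar h,\bar h)$ is coherent, since both its dimensions equal $d(\bar g)+n$.

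Let $W$ be the locus of $\bar g$. The locus of $\bar g+\bar h$ over $\acl(\bar h)$ is $W+\bar h$. By Proposition \ref{modular} it is defined over $\acl(\bar g+\bar h)$. Hence
\[H:=W-\bar g=(W+\bar h)-(\bar g+\bar h)\]
is defined both over $\acl(\bar g)$ and over $\acl(\bar g+\bar h)$. These fields are independent, so $H$ is defined over the base. The equation $W-w'=H$ thus holds for generic $w'\in W$, and so for all $w'\in W$. Therefore $H$ is a subgroup, and $W$ is a coset of it. Finally, subtract from $\bar g$ a point of $W$ lying in the base.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equality}]
Let $(a,b)$ be an extremal $n$-pair. We first give it coherent coordinates.

Attach a path $e_0,\ldots,e_n$ at $a$, and add $e_n$ to the base. By Lemma \ref{paths} we now have $e_{n-1}\in\acl(a)$, with $d(e_{n-1})=\delta(e_{n-1})=1$. So $\acl(a)$ contains an element $x$ with $\delta(x)=1$. In the same way we obtain $y\in\acl(b)$ with $\delta(y)=1$.

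Over the new base, attach another path $e_0,\ldots,e_n$ at $a$. Each $\acl(e_i)$ contains a conjugate $x_i$ of $x$ or of $y$. It does not lie in $\acl(e_{i+1})$, so $e_i\in\acl(e_{i+1},x_i)$. Once $e_n$ is added to the base, $a$ is therefore interalgebraic with $\bar x=(x_0,\ldots,x_{n-1})$. Similarly $b$ becomes interalgebraic with an $n$-tuple $\bar y$ of elements with $\delta\leq 1$. All these extensions are free, so $\bar x\bar y$ is coherent.

It is also indecomposable. Suppose it splits into independent nonempty parts $\bar x'\bar y'$ and $\bar x''\bar y''$. Then
\[1=d(\bar x/\bar y)=d(\bar x'/\bar y')+d(\bar x''/\bar y'').\]
No $x_i$ lies in $\acl(\bar y)$, so one of $\bar x',\bar x''$ is empty. The same holds for $\bar y$. So the two parts are $\bar x$ and $\bar y$. But these are dependent, as $n+1<2n$.

Since $\bar x,\bar y$ are dependent and $\acl(\bar x)\cap\acl(\bar y)=M\cap K$, Proposition \ref{modular} shows that some $x_i$ is field-like. Now apply Theorem \ref{tri}(2).
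\end{proof}

\section{Passage to the finite}\label{passage}

The correspondences above may be defined over a large field. Nevertheless $F$ lies in the field where the points were given.

\begin{lem}\label{subfield}
Let $K_0\in M$ be an internal subfield, and $F\in M$ a pseudo-finite subfield with $\delta(F)=1$. Suppose $x\in K_0$ is interalgebraic with $\lambda\in F$, and $\delta(\lambda)=1$. Then $F\subset K_0$.
\end{lem}

\begin{proof}
Let $Z$ be the locus of $(x,\lambda)$. Let $\Lambda$ be the set of $\lambda'\in F$ such that $(x',\lambda')\in Z$ for some $x'\in K_0$. Then $\delta(\Lambda)=1$.

Suppose $F_0=F\cap K_0$ is a proper subfield of $F$. Then $|F_0|\leq|F|^{1/2}$, so some power $Q$ of $|F_0|$ satisfies $N^{1/4}\leq Q\leq N^{2/3}$. Since $\mathrm{Gal}(FK_0/K_0)=\mathrm{Gal}(F/F_0)$ internally, there is an internal automorphism $\sigma$ of $K$ that fixes $K_0$ and acts on $F$ as the $Q$-th power map.

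For $x',\lambda'$ as above we have $(x',\lambda'^Q)\in\sigma(Z)$. Eliminating $x'$, we find a nonzero polynomial $\phi$ of standard degree with $\phi(\lambda',\lambda'^Q)=0$ for all $\lambda'\in\Lambda$. Since $Q>\deg\phi$, the polynomial $\phi(T,T^Q)$ is nonzero. So $\delta(\Lambda)\leq2/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Suppose the statement fails for some $n,\Delta,\eta$. For each $j$ take a counterexample $(k_j,V_j,X_j)$ with $\epsilon=1/j$ and $C=j$, and let $N_j=|X_j|$. As the degrees are bounded, the ultraproduct $V$ is an irreducible, indecomposable variety, of some dimension $r$. Let $M$ contain $V$ and $X$.

By (D2) there is $\bar x\in V\cap X^n$ with $\delta(\bar x)\geq r$. Since $\delta(\bar x)\leq d(\bar x)\leq r$, the tuple is coherent and its locus is $V$. Apply Theorem \ref{tri}. Let $Z_i$ be the locus of $(x_i,g_i)$ or of $(x_i,\lambda_i)$, and let $W$ be the locus of $\bar g$ or of $\bar\lambda$. These have standard degree, and $V$ corresponds to $W$ via the $Z_i$.

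In the second case, consider the points of $V\cap X^n$ that correspond to a point of $W(F)$. They form a set that is definable over the base and contains $\bar x$, so it has $\delta\geq r$. By Lemma \ref{subfield}, $F$ lies in the subfield internally generated by $X$.

In either case, \L o\'s's theorem gives the conclusion for almost all $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{incidences}]
Take an ultraproduct of counterexamples, with $N=m^{1/2}$, and put the data in the base. We obtain an edge $(a,b)$ with $\delta(a),\delta(b)\leq2$ and $\delta(ab)\geq3$. So $\delta(a/b)\geq1$ and $\delta(b/a)\geq1$.

Let $E=\acl(a)\cap\acl(b)$. The loci of $a$ and $b$ over $E$ contain infinitely many points of $A$ and $B$ respectively. If $a,b$ were independent over $E$, then $\rho$ would vanish on the product of these loci, giving a $K_{s,s}$. So
\[2\geq d(a/E)>d(a/b)\geq1,\]
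and likewise for $b$. It follows that $E=M\cap K$, and $(a,b)$ is a $2$-pair. By \eqref{lp} we have $2\delta(ab)\leq2\delta(a)+\delta(b)\leq6$, so it is extremal.

By Theorem \ref{plane}, $a$ becomes interalgebraic with some $(\lambda_1,\lambda_2)\in F^2$, where $\delta(F)=1$. Add $\lambda_2$ to the base. Then $\delta(\lambda_1)=1$, and $\lambda_1$ is interalgebraic with a coordinate of $a$. By Lemma \ref{subfield}, $F$ lies in the ultraproduct of the fields $k_0$. This contradicts their choice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{expansion}]
We may assume $\eta<1$. The graph $V$ of $f$ is an indecomposable surface. Suppose $|f(A,A)|<|A|^{1+\epsilon}$, and let $X=A\cup f(A,A)$. Then $|A|\leq|X|\leq2|A|^{1+\epsilon}$, and $|V\cap X^3|\geq|A|^2$. For small $\epsilon$ and large $C$, Theorem \ref{finite} applies with $\eta/2$ in place of $\eta$. Both its alternatives are excluded by hypothesis.
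\end{proof}

\subsection{Open questions}
\begin{enumerate}
\item Is there a trichotomy for coordinates of higher dimension, in general position in the sense of \cite{BB}? The field case would have to allow sets such as $\{(t,t^Q):t\in F\}$, where $Q$ is a small but infinite power of $p$.
\item What is the best $\epsilon$ in Corollary \ref{incidences}? Our argument concerns configurations close to the extremal count. Further from it, one should expect smaller subfields to play a role.
\end{enumerate}

\end{document}
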